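\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\ch}{\chi^h_-}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Fp}{\mathbb{F}_p}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Coarse multiplicativity of Heegaard genus]{Heegaard genus is coarsely multiplicative in congruence covers of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed non-Haken hyperbolic 3-manifold. We show that almost every congruence cover of $M$ of prime level has Heegaard genus equal, up to an absolute constant, to the degree times the genus of $M$. For a random 3-manifold, the lifted Heegaard splitting is of minimal genus up to a factor tending to $1$. Both statements also hold along a cofinal congruence tower. We deduce them from a Selberg-type theorem which needs no arithmeticity: there is one constant $\lambda_0>0$ such that, for every closed hyperbolic 3-manifold, almost every congruence cover of prime level has no new Laplace eigenvalue below $\lambda_0$.
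\end{abstract}

\section{Introduction}

Let $M$ be a closed orientable hyperbolic 3-manifold of Heegaard genus $g(M)$, and put $\ch(M)=2g(M)-2$. Heegaard splittings lift, so a cover $M'\to M$ of degree $[M':M]$ satisfies
\begin{equation}\label{trivial}
\frac{\ch(M')}{[M':M]}\le \ch(M).
\end{equation}
The infimum of the left side over a family of covers is the \emph{infimal Heegaard gradient} of the family. It measures how much better one can do than lifting a splitting of $M$.

Lackenby \cite{lac} introduced this invariant in his approach to the virtual Haken conjecture. Over the family of all finite covers it is zero, by Agol's virtual fibering theorem \cite{agol}. Congruence covers behave differently.

\begin{theorem}[\cite{lac}]
If $M$ is arithmetic, then its congruence covers have positive infimal Heegaard gradient.
\end{theorem}

For general $M$, Jeon \cite{jeon} built congruence towers with genus at least $[M':M]^{1/8-\epsilon}$, where the exponent is independent of $M$. Long, Lubotzky and Reid \cite{llr} found cofinal towers with positive gradient, using the expansion theorem of Bourgain and Gamburd \cite{bg}; see \cite{sv} for expansion at square-free levels. In the non-arithmetic case these expansion theorems give constants which depend on the heights of the matrix entries of $\pi_1(M)$. They show that the gradient is positive, but they do not relate its size to the topology of $M$.

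Here we find that size. Let $M(P)$ be the principal congruence cover of prime level $P$. A \emph{cover of level $P$} is any cover lying between $M(P)$ and $M$; the Hecke-type covers are examples. We say that something holds for \emph{almost every $P$} if it fails for only $O_M(X^{1/2})$ of the roughly $X/\log X$ prime ideals of norm at most $X$.

The \emph{width} of $M$ is the least $k$ such that $M$ can be built by attaching handles one at a time so that, at every stage, the genera of the boundary components add up to at most $k$. If $M$ is non-Haken, then $\wid(M)=g(M)$ by work of Scharlemann and Thompson.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $M$ be a closed orientable hyperbolic 3-manifold. For almost every $P$, every cover $M'$ of level $P$ satisfies
\begin{equation*}
\frac{\ch(M')}{[M':M]}\ge 2c\,\wid(M).
\end{equation*}
In particular, if $M$ is non-Haken, then
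\begin{equation*}
c\,\ch(M)\le \frac{\ch(M')}{[M':M]}\le \ch(M).
\end{equation*}
\end{theorem}

When $M$ contains a long product region we obtain the sharp constant. Fix a closed orientable hyperbolic surface $S$ and a number $L\ge1$. A \emph{block} in $M$ is the image of a smooth embedding $S\times[0,1]\to M$ whose derivative distorts lengths by a factor of at most $L$. An \emph{$(S,L)$-neck of length $n$} is a sequence of blocks $N_1,\dots,N_n$ in which the top of $N_j$ is the bottom of $N_{j+1}$, and which are otherwise disjoint. A \emph{circular} neck is defined in the same way, with indices taken modulo $n$.

\begin{theorem}\label{neck}
There is a constant $C=C(S,L)$ with the following property. Let $M$ be a closed orientable hyperbolic 3-manifold containing an $(S,L)$-neck of length $n$. For almost every $P$, every cover $M'$ of level $P$ satisfies
\begin{equation*}
\frac{\ch(M')}{[M':M]}\ge \Big(1-\frac Cn\Big)|\chi(S)|.
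\end{equation*}
For a circular neck, $|\chi(S)|$ can be replaced by $2|\chi(S)|$.
\end{theorem}

This computes the Heegaard gradient asymptotically in two basic families. The first is the model of Dunfield and Thurston \cite{dt}: two handlebodies of genus $g\ge2$ are glued by the $k$-th step of a random walk on the mapping class group, whose step distribution is symmetric with finite generating support.

\begin{corollary}\label{random}
\emph{(i)} Let $\epsilon>0$. With probability tending to $1$ as $k\to\infty$, the random 3-manifold $M$ is hyperbolic and, for almost every $P$, every cover $M'$ of level $P$ satisfies
\begin{equation*}
2g-2-\epsilon\le \frac{\ch(M')}{[M':M]}\le 2g-2 .
\end{equation*}
\emph{(ii)} Let $\phi:S\to S$ be an orientation-preserving pseudo-Anosov map, and let $M$ be the mapping torus of $\phi^n$. For almost every $P$,
\begin{equation*}
2|\chi(S)|-\frac{C_\phi}{n}\le \frac{\ch(M(P))}{[M(P):M]}\le 2|\chi(S)|+\frac{4}{[M(P):M]} ,
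\end{equation*}
where $C_\phi$ depends only on $\phi$.
\end{corollary}

The $\epsilon$ in (i) cannot be removed; see Section 8. All of these bounds persist along a tower.

\begin{theorem}\label{tower}
Every closed orientable hyperbolic 3-manifold $M$ has a tower of regular congruence covers
\begin{equation*}
\dots\to M_i\to\dots\to M_1\to M,\qquad \textstyle\bigcap_i\pi_1(M_i)=1,
\end{equation*}
such that the conclusions of Theorem \ref{main}, and of Theorem \ref{neck} when it applies, hold for every $M'=M_i$.
\end{theorem}

The proofs rest on a spectral statement of independent interest. For congruence arithmetic manifolds, Selberg's theorem and its generalizations give a spectral gap which does not depend on the manifold. We show that such a gap exists without arithmeticity, outside a sparse set of levels.

\begin{theorem}\label{selberg}
For every $\epsilon>0$ there is $\lambda(\epsilon)>0$ with the following property. Let $M$ be any closed orientable hyperbolic 3-manifold. For all but $O_{M,\epsilon}(X^\epsilon)$ of the prime ideals $P$ of degree one and norm at most $X$, the cover $M(P)\to M$ has deck group $PSL_2(\Fp)$, where $p=\mathrm N(P)$, and has no new Laplace eigenvalue below $\lambda(\epsilon)$.
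\end{theorem}

To prove Theorem \ref{selberg}, we combine the flattening lemma of \cite{bg} with an average over primes. Counting prime divisors of traces to remove the dependence on $M$ is the idea behind Jeon's exponent. Averaging over primes was also used by Breuillard and Gamburd \cite{brg} to get expansion uniform over all generating sets of $SL_2(\Fp)$. Their result concerns Cayley graphs, and the usual passage from a Cayley graph to the Laplacian loses a factor depending on $M$. We work instead with orbit points in a hyperbolic ball of radius about $\log p$, so that all such factors disappear as $p\to\infty$.

Earlier lower bounds for the gradient apply an isoperimetric inequality to one surface of a sweepout of the cover. We push the whole sweepout down to $M$. The spectral gap forces the sheets of the cover to be swept almost simultaneously, so the average over the sheets is close to a sweepout of $M$ itself. Our use of long product regions is related to that of Hass, Thompson and Thurston \cite{htt}.

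Section 2 collects the results that we quote. Theorems \ref{selberg} and \ref{tower} are proved in Sections 3 and 4. Section 5 describes the averaged sweepout. We use it to prove Theorem \ref{main} in Section 6, and Theorem \ref{neck} and its corollary in Section 7. Section 8 discusses the limits of the results.

\section{Some Background}

\subsection{Congruence Subgroups}
Write $M=\HH/\Gamma$. After conjugation, the preimage of $\Gamma$ in $SL_2(\mathbb C)$ lies in $SL_2(\mathcal O)$, where $\mathcal O=\mathcal O_K[1/b]$ for a number field $K$ and a positive integer $b$; see Chapter 3 of \cite{mr}. We fix such a choice. A nonzero prime ideal $P$ of $\mathcal O$ gives a homomorphism
\begin{equation*}
\rho_P:\Gamma\to PSL_2(\mathcal O/P),
\end{equation*}
whose kernel $\Gamma(P)$ is the fundamental group of $M(P)$. The ideal $P$ has \emph{degree one} if its norm is a rational prime $p$. Only $O(X^{1/2})$ prime ideals of norm at most $X$ have higher degree.

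Let $q:M'\to M$ be a finite cover. The space $L^2(M')$ is the orthogonal sum of the functions pulled back from $M$ and the \emph{new} functions, which sum to zero on each fiber. The Laplacian preserves both summands. We say that the cover has \emph{gap $\lambda$} if all its eigenvalues on new functions are at least $\lambda$. Gap $\lambda$ passes to intermediate covers of $M$, and a composition of covers with gap $\lambda$ has gap $\lambda$.

\subsection{Expansion in Finite Groups}
We use the flattening lemma of Bourgain and Gamburd.

\begin{theorem}[{\cite[Proposition 2]{bg}}]\label{flat}
For $0<\theta<3/4$ there is $\eta>0$ such that the following holds for all large $p$. Let $\nu$ be a symmetric probability measure on $SL_2(\Fp)$ with $\|\nu\|_\infty<p^{-\theta}$ and $\|\nu\|_2>p^{-3/2+\theta}$. Suppose that $(\nu*\nu)(H)<p^{-\theta}$ for every proper subgroup $H$. Then $\|\nu*\nu\|_2<p^{-\eta}\|\nu\|_2$.
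\end{theorem}

Let $G=PSL_2(\Fp)$, and let $\pi$ be the left regular representation on the space $\ell^2_0(G)$ of functions with sum zero. The next consequence is standard.

\begin{corollary}\label{norm}
For $\theta>0$ there is $\delta\in(0,1)$ such that the following holds for all large $p$. If $\nu$ is a probability measure on $G$ with $\nu(gH)\le p^{-\theta}$ for all cosets of proper subgroups $H$, then $\|\pi(\nu)\|\le p^{-\delta}$.
\end{corollary}

\begin{proof}
Lift $\nu$ to $SL_2(\Fp)$ by splitting each mass equally. The hypothesis still holds, since a proper subgroup of $SL_2(\Fp)$ has proper image in $G$. It also holds for $\check\nu(g)=\nu(g^{-1})$, and it is preserved by convolution. Put $\nu_0=\nu*\check\nu$ and $\nu_{j+1}=\nu_j*\nu_j$.

Apply Theorem \ref{flat} with $\min(\theta/2,1/4)$ in place of $\theta$. It gives $\|\nu_j\|_2\le p^{-5/4}$ for some $j\le J(\theta)$. Let $t$ be the largest eigenvalue of $\nu_0$ on functions with sum zero. Its multiplicity is at least $(p-1)/2$, the least dimension of a nontrivial representation of $SL_2(\Fp)$. Taking traces,
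\begin{equation*}
\tfrac{p-1}{2}\,t^{2^{j+1}}\le p^3\|\nu_j\|_2^2\le p^{1/2}.
\end{equation*}
Since $\|\pi(\nu)\|^2\le t$, we may take $\delta=2^{-J-4}$.
\end{proof}

\subsection{Sweepouts}
A Heegaard splitting of a 3-manifold $N$ gives a family of surfaces $Q_s$, $0<s<1$, which degenerate to the two spines. They bound handlebodies $A_s$ which vary continuously in measure from the empty set to $N$. A \emph{sweepout} is the image of such a family under a smooth family of diffeomorphisms isotopic to the identity.

\begin{theorem}\label{sweep}
A closed orientable hyperbolic 3-manifold $N$ has a sweepout by surfaces of genus $g(N)$ and area at most $14\,\ch(N)$.
\end{theorem}

\begin{proof}
By min-max theory \cite{cd}, the infimum of the maximal area over all such sweepouts is $\sum n_i\area(\Sigma_i)$, for closed minimal surfaces $\Sigma_i$ and positive integers $n_i$. Ketover \cite{ket} proved that
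\begin{equation*}
\sum_{\text{orientable}} n_i\,g(\Sigma_i)+\frac12\sum_{\text{non-orientable}} n_i\,(g(\Sigma_i)-1)\le g(N),
\end{equation*}
where the genus of a non-orientable surface is its number of cross-caps. The Gauss equation gives $\area(\Sigma_i)\le-2\pi\chi(\Sigma_i)$. So the infimum is at most $4\pi g(N)$, which is less than $14\,\ch(N)$ because $g(N)\ge2$.
\end{proof}

\subsection{Width and the Thick Part}
The \emph{total genus} of a surface is the sum of the genera of its components. In a thin decomposition of an irreducible 3-manifold, the thin levels are incompressible \cite{st}. For a non-Haken manifold a thin decomposition is therefore a Heegaard splitting, which gives the following; see also \cite{lac,hsw}.

\begin{theorem}[\cite{st}]\label{ST}
If $M$ is closed, orientable, irreducible and non-Haken, then $\wid(M)=g(M)$.
\end{theorem}

We also need a standard form of the J\o rgensen--Thurston triangulation of the thick part.

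\begin{lemma}\label{thick}
There is an absolute constant $K_0\ge1$ with the following property. Every closed orientable hyperbolic 3-manifold $M$ contains disjoint solid tori, called \emph{tubes}, whose exterior $M_0$ has a simplicial triangulation such that
\begin{enumerate}
\item[(a)] each lift of a tetrahedron to $\HH$ has diameter at most $K_0$;
\item[(b)] each unit ball in $\HH$ meets at most $K_0$ such lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a Margulis constant. From each Margulis tube of radius $r\ge3$, remove the concentric open tube of radius $r-1$. Every remaining point is within distance $3$ of the thick part, so the injectivity radius of $M$ is bounded below on $M_0$. The boundary tori have principal curvatures between $\tanh 2$ and $\coth 2$, and they have disjoint collars of width $1$. Thus $M_0$ has bounded geometry with absolute constants. It therefore has a triangulation whose simplices are uniformly bilipschitz to the standard simplex \cite{bow}; compare \cite{kr}. Properties (a) and (b) follow.
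\end{proof}

\section{Proof of Theorems \ref{selberg} and \ref{tower}}

In this section and the next, $C_M$ denotes a positive constant which depends only on $M$ and $\mathcal O$, and which may change from line to line. Fix $o\in\HH$ and a compact fundamental domain $\mathcal D$ for $\Gamma$ lying within distance $D$ of $o$. Put
\begin{equation*}
B(r)=\{\gamma\in\Gamma : d(o,\gamma o)\le r\}.
\end{equation*}
Comparing volumes gives $C_M^{-1}e^{2r}\le |B(r)|\le C_Me^{2r}$.

Let $X$ be large, and let $\mathcal P(X)$ be the set of prime ideals of degree one with norm in $[X,2X)$. For $P\in\mathcal P(X)$ define
\begin{equation*}
\beta(P)=\max_{gH}\frac{|\{\gamma\in B(\log X):\rho_P(\gamma)\in gH\}|}{|B(\log X)|},
\end{equation*}
where $gH$ runs over the cosets of proper subgroups of $PSL_2(\Fp)$. The next lemma is proved in Section 4.

\begin{lemma}\label{average}
$\sum_{P\in\mathcal P(X)}\beta(P)^5\le C_M$.
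\end{lemma}

\begin{proof}[Proof of Theorem \ref{selberg}]
By Lemma \ref{average}, all but $C_MX^\epsilon$ members of $\mathcal P(X)$ satisfy
\begin{equation}\label{good}
\beta(P)\le X^{-\epsilon/5}.
\end{equation}
Summing over dyadic ranges, it is enough to prove the conclusion for these $P$ when $X$ is large in terms of $M$ and $\epsilon$. Since $\beta(P)<1$, the map $\rho_P$ is onto $G=PSL_2(\Fp)$.

Put $R=\log X-2D$. For $x,y\in\mathcal D$ let
\begin{equation*}
B_{x,y}=\{\gamma\in\Gamma:d(x,\gamma y)\le R\}.
\end{equation*}
This set lies between $B(\log X-4D)$ and $B(\log X)$. So the image under $\rho_P$ of the uniform measure on $B_{x,y}$ gives each coset of a proper subgroup mass at most $C_MX^{-\epsilon/5}\le p^{-\epsilon/6}$. By Corollary \ref{norm},
\begin{equation}\label{opbound}
\Big\|\sum_{\gamma\in B_{x,y}}\pi(\rho_P(\gamma))\Big\|\le |B_{x,y}|\,p^{-\delta}\le C_MX^{2-\delta}.
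\end{equation}
The point is that $\delta\in(0,1)$ depends only on $\epsilon$.

Suppose that $f$ is a new eigenfunction on $M(P)$ with eigenvalue $1-t^2$, where $1-\delta/2\le t\le1$. Regard $f$ as a function on $\HH$, and define $F:\HH\to\ell^2_0(G)$ by
\begin{equation*}
F(z)(\rho_P(\gamma))=f(\gamma^{-1}z).
\end{equation*}
Then $F(\gamma z)=\pi(\rho_P(\gamma))F(z)$. Choose $x\in\mathcal D$ at which $\|F\|$ is maximal.

The average of $F$ over the sphere of radius $r$ about $x$ is $\frac{\sinh tr}{t\sinh r}F(x)$. Integrating over the ball of radius $R$ about $x$ and unfolding, we get
\begin{equation*}
\Big(4\pi\int_0^R\frac{\sinh tr\,\sinh r}{t}\,dr\Big)F(x)=\int_{\mathcal D}\ \sum_{\gamma\in B_{x,y}}\pi(\rho_P(\gamma))F(y)\,dy .
\end{equation*}
The scalar on the left is at least $C_M^{-1}X^{1+t}\ge C_M^{-1}X^{2-\delta/2}$. By \eqref{opbound}, the right side has norm at most $C_MX^{2-\delta}\|F(x)\|$. This is impossible for large $X$. So the theorem holds with $\lambda(\epsilon)=1-(1-\delta/2)^2$.
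\end{proof}

From now on we put $\lambda_0=\lambda(1/2)\in(0,1)$. This is an absolute constant. For almost every $P$, every cover of level $P$ has gap $\lambda_0$. In Sections 5--7 we prove the lower bounds of Theorems \ref{main} and \ref{neck} for \emph{every} finite cover with gap $\lambda_0$. Granting this, we can construct the tower.

\begin{proof}[Proof of Theorem \ref{tower}]
Put $\Gamma_0=\Gamma$. Given $\Gamma_i$, apply Theorem \ref{selberg} to $\HH/\Gamma_i$, with the same ring $\mathcal O$. We obtain a prime ideal $P_{i+1}$, different from the earlier ones, such that the cover of $\HH/\Gamma_i$ defined by $\Gamma_{i+1}=\Gamma_i\cap\Gamma(P_{i+1})$ has gap $\lambda_0$. Then each $M_i=\HH/\Gamma_i$ is a regular congruence cover of $M$ with gap $\lambda_0$.

If $\gamma\in\Gamma$ is nontrivial, then $\tr^2\gamma-4$ is nonzero and lies in only finitely many prime ideals. Hence $\bigcap_i\Gamma_i=1$.
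\end{proof}

\section{Proof of Lemma \ref{average}}

Put $\ell=\log X$. Choose $\gamma_0,\dots,\gamma_4\in B(\ell)$ independently and uniformly at random, and set
\begin{equation*}
a_i=\gamma_0^{-1}\gamma_i,\qquad w=\big[[a_1,a_2],[a_3,a_4]\big].
\end{equation*}
Then $a_i\in B(2\ell)$ and $w\in B(32\ell)$.

By Dickson's classification, a proper subgroup of $PSL_2(\Fp)$ is metabelian or has order at most $60$. In the second case, each of its cosets is a union of at most $60$ cosets of the trivial subgroup. So some coset of a metabelian subgroup contains $\rho_P(\gamma_0)$ with probability at least $\beta(P)/60$. If this coset contains all five elements $\rho_P(\gamma_i)$, then $\rho_P(w)=1$. Therefore
\begin{equation}\label{five}
\beta(P)^5\le 60^5\operatorname{Prob}\big(\rho_P(w)=1\big).
\end{equation}

\begin{claim}\label{c1}
$\operatorname{Prob}(w=1)\le C_M\ell^2X^{-2}$.
\end{claim}

\begin{proof}
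The centralizer $Z(a)$ of a nontrivial element $a\in\Gamma$ is infinite cyclic. Its generator has translation length at least the systole $s$ of $M$. So a left coset of $Z(a)$ meets $B(r)$ in at most $1+2r/s$ elements.

The probability that $a_1=1$ or $a_3=1$ is at most $C_MX^{-2}$. Given $\gamma_0$ and $\gamma_1$ with $a_1\ne1$, the equation $[a_1,a_2]=1$ confines $\gamma_2$ to one coset of $Z(a_1)$. This has probability at most $C_M\ell X^{-2}$.

Now fix $\gamma_0,\dots,\gamma_3$ with $v=[a_1,a_2]\ne1$ and $a_3\ne1$. If $w=1$, then $[a_3,a_4]$ is one of the at most $C_M\ell$ elements of $Z(v)\cap B(8\ell)$. Each value of $[a_3,a_4]$ confines $\gamma_4$ to one coset of $Z(a_3)$. So there are at most $C_M\ell^2$ choices of $\gamma_4$.
\end{proof}

The second claim is essentially Lemma 3.1 of \cite{jeon}.

\begin{claim}\label{c2}
If $w\in B(32\ell)$ is nontrivial, then $\rho_P(w)=1$ for at most $C_M$ ideals $P\in\mathcal P(X)$.
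\end{claim}

\begin{proof}
Fix a finite symmetric generating set of $\Gamma$, and an integer $m\geq1$ which clears the denominators of its matrix entries. Since $M$ is compact, $w$ has word length $k\le C_M\ell$. The element $w$ is loxodromic, so
\begin{equation*}
\alpha=m^{2k}(\tr^2w-4)
\end{equation*}
is a nonzero element of $\mathcal O_K$. All its Galois conjugates have absolute value at most $e^{C_Mk}$, so $|\mathrm N(\alpha)|\le X^{C_M}$. Each $P$ with $\rho_P(w)=1$ contains $\alpha$ and has norm at least $X$. The claim follows.
\end{proof}

Since $|\mathcal P(X)|\le C_MX$, the two claims give
\begin{equation*}
\sum_{P\in\mathcal P(X)}\operatorname{Prob}\big(\rho_P(w)=1\big)\le C_MX\cdot\ell^2X^{-2}+C_M\le C_M .
\end{equation*}
Together with \eqref{five}, this proves Lemma \ref{average}. \qed

\section{A technical lemma for Theorems \ref{main} and \ref{neck}}

For the rest of the proofs, $q:M'\to M$ is a cover of degree $d$ with gap $\lambda_0$, and
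\begin{equation*}
h=\frac{\ch(M')}{d}.
\end{equation*}
Let $Q_s=\partial A_s$ be the sweepout of $M'$ given by Theorem \ref{sweep}. Define $u_s:M\to[0,1]$ by
\begin{equation*}
u_s(z)=\frac{|q^{-1}(z)\cap A_s|}{d}.
\end{equation*}
This is a continuous path in $L^1(M)$ from $u_0=0$ to $u_1=1$. Define a measure on $M$ by
\begin{equation*}
E_s(U)=\frac{\area\big(Q_s\cap q^{-1}(U)\big)}{d}+\int_Uu_s(1-u_s).
\end{equation*}
The first term dominates the total variation of $u_s$ on $U$. The second measures how far the sheets of the cover are from being swept simultaneously.

\begin{lemma}\label{energy}
\emph{(i)} There is an absolute constant $\kappa$ such that $E_s(M)\le\kappa h$ for all $s$.

\emph{(ii)} Let $\Omega$ be a closed ball in $\HH$ or the product $S\times[0,1]$. Let $\iota:\Omega\to M$ be an immersion whose derivative distorts lengths by a factor of at most $L$. If $a$ is the mean value of $u_s\circ\iota$ on $\Omega$, then
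\begin{equation*}
a(1-a)+\int_\Omega|u_s\circ\iota-a|\le C(\Omega,L)\,(\iota^*E_s)(\Omega).
\end{equation*}
Here $\iota^*E_s$ is the pullback of $E_s$, counted with multiplicity.
\end{lemma}

\begin{proof}
We drop the subscript $s$.

(i) The first term of $E(M)$ is at most $14h$. For the second we adapt Ledoux's proof \cite{led} of Buser's inequality. Let $\Theta$ be the operator on $L^2(M')$ which averages over spheres of radius $1$ in the universal cover. It multiplies an eigenfunction with eigenvalue $1-t^2$, where $t$ is real or imaginary, by
\begin{equation*}
\frac{\sinh t}{t\sinh 1}.
\end{equation*}
Hence $1-\Theta\ge0$. On new functions we have $1-\Theta\ge c_0$, where $c_0>0$ depends only on $\lambda_0$.

The new part of the indicator function $1_A$ is $f=1_A-u\circ q$, and $\|f\|^2=d\int_Mu(1-u)$. Therefore
\begin{equation*}
c_0\,d\int_Mu(1-u)\le\langle f,(1-\Theta)f\rangle\le\langle1_A,(1-\Theta)1_A\rangle .
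\end{equation*}
The last expression is the measure of the set of unit geodesic segments which begin in $A$ and end outside $A$, where each sphere of directions has mass $1$. Such a segment crosses $Q$. By Santal\'o's formula, this measure is at most $\area(Q)\le14dh$. So we can take $\kappa=14+14/c_0$.

(ii) Write $u$ for $u\circ\iota$. The Poincar\'e inequality for functions of bounded variation on $\Omega$ bounds $\int_\Omega|u-a|$ by a constant times the total variation of $u$. Also,
\begin{equation*}
a(1-a)=\operatorname{mean}\big(u(1-u)\big)+\operatorname{mean}\big((u-a)^2\big),
\end{equation*}
and $(u-a)^2\le|u-a|$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section all constants $C$ are absolute. Triangulate $M_0$ as in Lemma \ref{thick}, and let $V$ be the set of tetrahedra. Write $\sigma\sim\tau$ if two tetrahedra share a triangle. For $U\subset V$, let $\cut(U)$ be the number of triangles shared by a member of $U$ and a member of $V\setminus U$.

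We first round the averaged sweepout to an ordering of $V$ with small cuts. Then we turn this ordering into a handle decomposition of $M$.

\begin{lemma}\label{order}
There is an ordering $\sigma_1,\dots,\sigma_N$ of $V$ such that $\cut(\{\sigma_1,\dots,\sigma_j\})\le Ch$ for all $j$.
\end{lemma}

\begin{proof}
For each $\sigma\in V$ choose a point of $\sigma$, and let $\Omega_\sigma\subset\HH$ be the ball of radius $3K_0$ about a lift of it. Let $a_s(\sigma)$ be the mean value of $u_s$ on $\Omega_\sigma$. This is continuous in $s$, with $a_0=0$ and $a_1=1$.

If $\sigma\sim\tau$, then by Lemma \ref{thick}(a) the ball $\Omega_\sigma$ and some $\Gamma$-translate of $\Omega_\tau$ both contain a common ball of radius $2K_0$. Hence
\begin{equation*}
|a_s(\sigma)-a_s(\tau)|\le C\int_{\Omega_\sigma}|u_s-a_s(\sigma)|+C\int_{\Omega_\tau}|u_s-a_s(\tau)| .
\end{equation*}
By Lemma \ref{thick}(b), the immersed balls $\Omega_\sigma$ cover each point of $M$ at most $C$ times in total. So Lemma \ref{energy} gives
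\begin{equation}\label{discrete}
\sum_\sigma a_s(\sigma)\big(1-a_s(\sigma)\big)+\sum_{\sigma\sim\tau}|a_s(\sigma)-a_s(\tau)|\le Ch .
\end{equation}

Let $U(s)=\{\sigma:a_s(\sigma)>1/2\}$. If $\sigma\in U(s)$ and $\tau\notin U(s)$, then
\begin{equation*}
\tfrac14\le a_s(\sigma)\big(1-a_s(\tau)\big)\le a_s(\sigma)\big(1-a_s(\sigma)\big)+|a_s(\sigma)-a_s(\tau)| .
\end{equation*}
Thus $\cut(U(s))\le Ch$ by \eqref{discrete}.

Subdivide $[0,1]$ so finely that every $a_s(\sigma)$ changes by less than $1/4$ on each subinterval $[s,s']$. The sets $U(s)$ and $U(s')$ differ only in tetrahedra with $a_s(\sigma)\in[1/4,3/4]$, and by \eqref{discrete} there are at most $Ch$ of these. Change them one at a time; each change alters the cut by at most $4$. We obtain sets
\begin{equation}\label{seq}
\emptyset=U_0,U_1,\dots,U_m=V,\qquad |U_j\setminus U_{j-1}|\le1,\qquad \cut(U_j)\le Ch .
\end{equation}

It remains to make this sequence increasing, which we do by the argument of Bienstock and Seymour \cite{bs}. Keeping $m$ and the bound $Ch$ fixed, choose a sequence satisfying \eqref{seq} which minimizes $\sum\cut(U_j)$ and, subject to this, $\sum|U_j|$.

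Let $1<j<m$. Replacing $U_j$ by $U_{j-1}\cup U_j$ preserves the condition on successive differences. By minimality, $\cut(U_{j-1}\cup U_j)\ge\cut(U_j)$. The cut function is submodular, so $\cut(U_{j-1}\cap U_j)\le\cut(U_{j-1})$. Replacing $U_{j-1}$ by $U_{j-1}\cap U_j$ therefore preserves \eqref{seq}, and minimality gives $U_{j-1}\subset U_j$. This inclusion is obvious for $j=1$ and $j=m$. After deleting repetitions we have the required ordering.
\end{proof}

Orderings with small cuts are known to give thin decompositions of triangulated manifolds \cite{hsw}. In our setting we must also deal with the tubes, whose boundaries can contain arbitrarily many triangles.

\begin{lemma}\label{handles}
If $V$ has an ordering in which every initial segment has cut at most $k$, then $\wid(M)\le Ck$.
\end{lemma}

\begin{proof}
Since $M_0$ is connected, $k\ge1$. Let $Y_j$ be the union of $\sigma_1,\dots,\sigma_j$ and all the tubes which meet them. Let $W_j$ be the regular neighborhood of $Y_j$ formed in the second barycentric subdivision. Write $T^+$ for the corresponding neighborhood of a tube $T$. Then $W_0=\emptyset$ and $W_N=M$.

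To pass from $W_{j-1}$ to $W_j$, first add $T^+$ for each tube $T$ which meets $\sigma_j$ but no earlier tetrahedron. There are at most four such solid tori. They are disjoint from $W_{j-1}$, so each costs a $0$-handle and a $1$-handle. Then attach one handle for each face of $\sigma_j$ not yet present, including $\sigma_j$ itself, in order of dimension. This uses at most $23$ handles in all, and each raises the total genus of the boundary by at most one. So it is enough to show that $\Sigma=\partial W_j$ has total genus at most $Ck$.

Call a vertex \emph{mixed} if it lies both in some $\sigma_i$ with $i\le j$ and in some $\sigma_i$ with $i>j$. The link of a vertex is a sphere or a disc, so a mixed vertex lies in one of the triangles counted by the cut. Hence there are at most $3k$ mixed vertices. Let $\Sigma'$ be the part of $\Sigma$ lying in closed tetrahedra which have a mixed vertex. By Lemma \ref{thick}(b), $\Sigma'$ is a complex with at most $Ck$ simplices.

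Consider a tetrahedron $\sigma$ which meets $\Sigma$ and has no mixed vertex. It is disjoint from $\sigma_1\cup\dots\cup\sigma_j$. So $\Sigma\cap\sigma$ lies in the tori $\partial T^+$, where $T$ runs over the tubes in $Y_j$ which meet $\sigma$. Such a tube meets both an earlier and a later tetrahedron. Since $\partial T$ is connected, it contains a mixed vertex. It follows that $\Sigma\setminus\Sigma'$ is an open subset of a disjoint union of at most $3k$ tori.

Let $g$ be the total genus of $\Sigma$, and use real coefficients. Let $I$ be the image of $H_1(\Sigma\setminus\Sigma')$ in $H_1(\Sigma)$. By duality, the codimension of $I$ is at most $b_1(\Sigma')\le Ck$. So the intersection form has rank at least $2g-2Ck$ on $I$. On the other hand this rank is at most $6k$, because intersection numbers of cycles in $\Sigma\setminus\Sigma'$ can be computed in the tori. Hence $g\le(C+3)k$.
\end{proof}

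The two lemmas give $\wid(M)\le Ch$, which is the first inequality of Theorem \ref{main}. If $M$ is non-Haken, then $2\wid(M)=2g(M)\ge\ch(M)$ by Theorem \ref{ST}. The upper bound is \eqref{trivial}. \qed

\section{Proof of Theorem \ref{neck} and Corollary \ref{random}}

In this section the constants $C$ depend only on $S$ and $L$. The idea is to find a moment at which the sweepout has nearly filled one level of the neck and has barely entered another. The part of the Heegaard surface between these levels can then be capped off cheaply, and the result maps to $S$ with degree $\pm d$. The following lemma controls the caps.

\begin{lemma}\label{caps}
Let $F$ be a finite cover of $S$, not necessarily connected, and let $Y\subset F$ be a compact subsurface with smooth boundary. Then the total genus of $Y$ is at most $C(\area Y+\length\partial Y)$.
\end{lemma}

\begin{proof}
Discard the planar components of $Y$. Fix $r>0$ smaller than the injectivity radius of $S$, and let $y\in Y$. The component containing $y$ is not contained in the disc of radius $r$ about $y$. So each circle of radius $\rho\in[r/2,r)$ about $y$ either lies in $Y$ or meets $\partial Y$. One of these alternatives holds for a set of $\rho$ of measure at least $r/4$. Thus the disc contains either area at least $\pi r^2/4$ of $Y$, or length at least $r/4$ of $\partial Y$.

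A maximal $2r$-separated subset of $Y$ therefore has at most $C(\area Y+\length\partial Y)$ points. Lift a fixed triangulation of $S$ to $F$. Then $Y$ lies in a subcomplex with at most $C(\area Y+\length\partial Y)$ edges. The number of edges bounds the dimension of the image of $H_1(Y;\mathbb R)$ in $H_1(F;\mathbb R)$, and this dimension is at least twice the total genus of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neck}]
We may assume that $h\le2|\chi(S)|$ and that $n$ is large, since otherwise there is nothing to prove. Give each block its product metric, and let $m_j(s)$ be the mean value of $u_s$ on $N_j$. By continuity we can fix $s\in(0,1)$ with
\begin{equation*}
\sum_{j=1}^nm_j(s)=\frac n2 .
\end{equation*}
Write $A$, $Q$, $E$ and $m_j$ for the data at this $s$.

By Lemma \ref{energy}(i), $\sum_jE(N_j)\le2\kappa h\le C$. So at least $3n/4$ indices $j$ satisfy $E(N_j)\le C/n$. Call these indices \emph{good}. By Lemma \ref{energy}(ii), a good index satisfies
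\begin{equation*}
\min(m_j,1-m_j)\le C/n\le1/5 .
\end{equation*}
If every good index had $m_j\le1/5$, then we would have $\sum m_j\le n/4+n/5<n/2$. The opposite case is symmetric. So there are good indices $i$ and $j$ with $m_i\le C/n$ and $m_j\ge1-C/n$.

Use the coarea formula and Sard's theorem to choose a level $S\times\{t\}$ in the interior of each of $N_i$ and $N_j$. We can do this so that their full preimages $F_0,F_1\subset M'$ are transverse to $Q$, and so that the subsurfaces
\begin{equation*}
Y_0=F_0\cap A,\qquad Y_1=\overline{F_1\setminus A}
\end{equation*}
satisfy
\begin{equation}\label{small}
\area Y+\length\partial Y\le Cd/n,\qquad\text{where } Y=Y_0\sqcup Y_1 .
\end{equation}

Let $\mathcal R\subset M'$ be the preimage of the part of the neck between the two levels. That part of the neck is homeomorphic to $S\times[0,1]$. So there is a map $\varphi:\mathcal R\to S$ which restricts to a covering of degree $d$ on each of $F_0$ and $F_1$. With boundary orientations,
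\begin{equation*}
\partial(A\cap\mathcal R)=(Q\cap\mathcal R)+Y_0+(F_1-Y_1).
\end{equation*}
Thus $Z=(Q\cap\mathcal R)+Y_0-Y_1$ is a closed oriented surface homologous in $\mathcal R$ to $-F_1$, and $\varphi|_Z$ has degree $\pm d$.

The pieces of $Z$ are glued along the curves of $\partial Y$. Whenever such a curve is null-homotopic in $F_0\sqcup F_1$, cut $Z$ along it and cap both sides with discs. Extend $\varphi$ over the two discs by the same null-homotopy. This does not change the degree or the genus of any piece. Call the resulting closed surface $Z'$. Each remaining gluing curve is at least as long as the systole of $S$. By \eqref{small}, their number $k$ is at most $Cd/n$.

For a compact surface, let $\chi_-$ be the sum of $\max(0,-\chi)$ over its components. A connected piece of genus $g$ with $e$ boundary curves has $\chi_-\le\max(0,2g-2)+e$. The pieces which come from $Q$ have total genus at most that of $Q$, so they contribute at most $\ch(M')+k$ to $\chi_-(Z')$. By Lemma \ref{caps} and \eqref{small}, the pieces which come from $Y$ contribute at most $Cd/n+k$. Kneser's inequality for maps between closed surfaces now gives
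\begin{equation*}
d\,|\chi(S)|\le\chi_-(Z')\le\ch(M')+Cd/n .
\end{equation*}
This is the required bound.

If the neck is circular, the two levels cut it into two products. We apply the construction to both. The pieces of $Q$ which occur have disjoint interiors, so their total genus is still at most that of $Q$. Hence $2d\,|\chi(S)|\le\ch(M')+Cd/n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
Let $T_\phi$ be the hyperbolic mapping torus of a pseudo-Anosov map $\phi:S\to S$. Cutting $T_\phi$ along a smooth fiber gives a manifold which is $L$-bilipschitz to $S\times[0,1]$, for some $L=L(\phi)$.

(i) The random manifold is hyperbolic with probability tending to $1$ \cite{maher}. Feller, Sisto and Viaggi \cite{fsv} show that, with suitable base points, random 3-manifolds of genus $g$ converge geometrically to the infinite cyclic cover of $T_\phi$, for a fixed pseudo-Anosov map $\phi$ of the genus $g$ surface. In particular, for each fixed $n$ and with probability tending to $1$, the random manifold contains a smoothly embedded $2$-bilipschitz copy of $n$ consecutive fundamental domains of this cover. This copy is an $(S,2L)$-neck of length $n$.

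Choose $n$ with $C(S,2L)(2g-2)/n\le\epsilon$ and apply Theorem \ref{neck}. The upper bound is \eqref{trivial}.

(ii) The manifold $M$ is the $n$-fold cyclic cover of $T_\phi$. For $n\geq3$ it is therefore a circular $(S,L)$-neck of length $n$, and Theorem \ref{neck} gives the lower bound. Smaller $n$ are covered by enlarging $C_\phi$.

For almost every $P$ the deck group of $M(P)$ is $PSL_2(\Fp)$, which has no nontrivial cyclic quotient. So the preimage $F$ of the fiber is connected, and it is a fiber of $M(P)$. A bundle with fiber $F$ has a Heegaard splitting of genus $2g(F)+1$. Hence $\ch(M(P))\le2|\chi(F)|+4$, which is the upper bound.
\end{proof}

\section{Final Comments}

\noindent(1) The constant $c$ in Theorem \ref{main} cannot be $1$, and the $\epsilon$ in Corollary \ref{random}(i) cannot be $0$. In fact, for every $M$ the inequality \eqref{trivial} is strict for all but finitely many of the covers $M(P)$.

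To see this, take a one-vertex spine of a handlebody in a minimal genus splitting of $M$. Its preimage in $\HH$ is a Cayley graph of $\Gamma$. Since $\Gamma$ is not free, this graph contains an embedded cycle. A ball in $\HH$ containing the cycle embeds in $M(P)$ for all but finitely many $P$. By Frohman's lemma \cite{fro}, a splitting of an irreducible manifold whose spine has a cycle inside a ball is reducible, and hence stabilized. So the lifted splitting is not minimal. Corollary \ref{random}(i) says that, for a random manifold, it nevertheless has almost minimal genus.

\medskip
\noindent(2) We do not prove the theorems for all large primes. The exceptional set enters only through Lemma \ref{average}. If one could show that $\beta(P)\le\mathrm N(P)^{-\theta}$ for all large $P$ of degree one, with $\theta>0$ independent of $M$, then the results would hold for all but finitely many such $P$.

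\medskip
\noindent(3) Sections 5--7 use nothing about the cover except its gap. So they apply to any finite cover with no new eigenvalue below a given $\lambda>0$, with constants depending on $\lambda$. The dependence on $M$ in the known expansion theorems was what prevented such an argument for non-arithmetic congruence covers, and Theorem \ref{selberg} removes it.

\begin{thebibliography}{99}

\bibitem{agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem{bs} D. Bienstock and P. Seymour, \emph{Monotonicity in graph searching}, J. Algorithms 12 (1991), 239--245.

\bibitem{bg} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem{bow} B. Bowditch, \emph{Bilipschitz triangulations of riemannian manifolds}, preprint, 2020.

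\bibitem{brg} E. Breuillard and A. Gamburd, \emph{Strong uniform expansion in $SL(2,p)$}, Geom. Funct. Anal. 20 (2010), 1201--1209.

\bibitem{cd} T. Colding and C. De Lellis, \emph{The min-max construction of minimal surfaces}, Surveys in Differential Geometry VIII (2003), 75--107.

\bibitem{dt} N. Dunfield and W. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. 166 (2006), 457--521.

\bibitem{fsv} P. Feller, A. Sisto and G. Viaggi, \emph{Uniform models and short curves for random 3-manifolds}, arXiv:1910.09486.

\bibitem{fro} C. Frohman, \emph{The topological uniqueness of triply periodic minimal surfaces in $\mathbb R^3$}, J. Differential Geom. 31 (1990), 277--283.

\bibitem{htt} J. Hass, A. Thompson and W. Thurston, \emph{Stabilization of Heegaard splittings}, Geom. Topol. 13 (2009), 2029--2050.

\bibitem{hsw} K. Husz\'ar, J. Spreer and U. Wagner, \emph{On the treewidth of triangulated 3-manifolds}, J. Comput. Geom. 10 (2019), 70--98.

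\bibitem{jeon} B. Jeon, \emph{Heegaard genera in congruence towers of hyperbolic 3-manifolds}, Pacific J. Math. 259 (2012).

\bibitem{ket} D. Ketover, \emph{Genus bounds for min-max minimal surfaces}, J. Differential Geom. 112 (2019), 555--590.

\bibitem{kr} T. Kobayashi and Y. Rieck, \emph{A linear bound on the tetrahedral number of manifolds of bounded volume (after J\o rgensen and Thurston)}, Contemp. Math. 560 (2011), 27--42.

\bibitem{lac} M. Lackenby, \emph{Heegaard splittings, the virtually Haken conjecture and Property $(\tau)$}, Invent. Math. 164 (2006), 317--359.

\bibitem{led} M. Ledoux, \emph{A simple analytic proof of an inequality by P. Buser}, Proc. Amer. Math. Soc. 121 (1994), 951--959.

\bibitem{llr} D. Long, A. Lubotzky and A. Reid, \emph{Heegaard genus and property $\tau$ for hyperbolic 3-manifolds}, J. Topol. 1 (2008), 152--158.

\bibitem{mr} C. Maclachlan and A. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Graduate Texts in Mathematics 219, Springer, 2003.

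\bibitem{maher} J. Maher, \emph{Random Heegaard splittings}, J. Topol. 3 (2010), 997--1025.

\bibitem{sv} A. Salehi Golsefidy and P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012), 1832--1891.

\bibitem{st} M. Scharlemann and A. Thompson, \emph{Thin position for 3-manifolds}, Contemp. Math. 164 (1994), 231--238.

\end{thebibliography}

\end{document}
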